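# Tight bounds for the Frobenius problem and parametric integer programming

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kannan showed that the Frobenius number of $d$ integers of total bit length $L$ can be computed in time $L^{d^{O(d)}}$. We improve this to $L^{2^{O(d)}}$ and prove a matching lower bound. The problem is NP-hard with $O(\log L)$ integers, so time $L^{2^{o(d)}}$ is impossible unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{N^{o(1)}})$. It is also W[2]-hard in $d$. Analogous results hold for $\forall\exists$ integer programs. Finally, counting the integer points of a simplex is #W[1]-hard in the dimension.

## 1. Introduction

Numbers are written in binary, and $L$ denotes the input length. We consider three classical problems.

- **Frobenius.** Given positive integers ("coins") $a_1,\dots,a_d$ with gcd 1, find the largest integer $\mathrm{Fr}(a)$ that is not a nonnegative integer combination of them. The decision version asks whether $\mathrm{Fr}(a)\ge\theta$.
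- **Parametric integer programming (PIP).** Given rational polytopes $Q\subset\mathbb R^p$ and $P\subset\mathbb R^{p+n}$, described by inequalities, decide whether
$$\forall y\in Q\cap\mathbb Z^p\ \ \exists x\in\mathbb Z^n:\ (y,x)\in P.$$
- **Denumerant.** Given positive integers $a_1,\dots,a_d,b$, count the $x\in\mathbb N^d$ with $a\cdot x=b$.

### Previous results

Kannan [9] proved that Frobenius and PIP are polynomial in fixed dimension, and Eisenbrand and Shmonin [6] extended his algorithm. These algorithms refine the parameter space at every node of a Lenstra-type branching tree. For fixed $p$ this gives time $L^{n^{O(n)}}$. Even the improved branching of Reis and Rothvoss [17] is bounded only by $(\log n)^{O(n)}$ nodes. Bach, Eisenbrand, Rothvoss and Weismantel [1] record that the best known algorithms remain doubly exponential in $n$, and give a pseudopolynomial alternative.

For unrestricted $d$, Frobenius is NP-hard (Ramírez Alfonsín [16]) and in fact $\Sigma_2^P$-complete (Matsubara [11]; see Rothvoss [18]). These reductions use polynomially many coins, so they leave room for an algorithm with running time $2^{\mathrm{poly}(d)}L^{O(1)}$.

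Barvinok [2] computes denumerants in time $L^{O(d\log d)}$.

To our knowledge, it has been open whether the double exponential is necessary. It has also been open whether any of the three problems is fixed-parameter tractable in the dimension, as integer programming is.

### New results

Throughout, $C_n$ denotes a quantity of size $2^{2^{O(n)}}$.

**Theorem 1.** PIP can be decided in time $(C_nL)^{O(np+n^42^n)}$. In particular, the Frobenius number can be computed in time $C_d\,L^{O(d^42^d)}\le L^{2^{O(d)}}$.

**Theorem 2.** Given a Set Cover instance with budget $k\ge2$, one can compute in polynomial time:

(a) a PIP instance with $p=1$ and $n=\lceil\log_2k\rceil+5$ that is false if and only if there is a cover by at most $k$ sets;

(b) a list $a$ of $O(\log k)$ coins and an integer $\theta$ such that $\mathrm{Fr}(a)\ge\theta$ if and only if there is such a cover.

Set Cover is NP-hard, and it is W[2]-hard in $k$ [4]. This gives the following.

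**Corollary 3.**

1. Frobenius is NP-hard with $d=O(\log L)$. It has no $L^{2^{o(d)}}$ algorithm unless $\mathrm{NP}\subseteq\mathrm{DTIME}(2^{N^{o(1)}})$. It has no $L^{\mathrm{poly}(d)}$ algorithm unless NP has quasi-polynomial algorithms.
2. Frobenius is W[2]-hard in $d$.
3. Both statements hold for the complement of PIP with $p=1$, with $n$ in place of $d$.
4. Suppose that Set Cover with fixed budget $k$ requires time $N^{\Omega(k)}$ on inputs of length $N$. Then the optimal exponent of $L$ for PIP with $p=1$ and fixed $n$ lies between $\Omega(2^n)$ and $O(n^42^n)$.

**Theorem 4.** Counting the solutions of a $k$-SUM instance reduces in polynomial time to computing $k+1$ denumerants, each with $O(k)$ coins. Hence Denumerant is #W[1]-hard in $d$ under Turing reductions.

We do not use the Exponential Time Hypothesis, of which a refutation has recently been claimed (see the discussion in [20]).

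### Sources of the ideas

Theorem 2 rests on the normal form of Nguyen and Pak [12, §3]. They pack many bounded variables into one integer and unpack it inside the innermost existential block. They also replace a union of $2^a$ polytopes by one polytope with $a$ extra variables. We observe that a packed witness can be refuted by unpacking a single digit, so $k$ digits cost only $\log_2k+O(1)$ variables.

We combine this with their encoding of arithmetic progressions by continued fractions [13]. We do not use the partition theorem assumed in [12], which was disproved in [13]. Compression into logarithmic dimension also appears, for a different problem, in [10].

Theorem 1 follows the plan of [6, 9, 12]: split the parameter space into few pieces, on each of which one argument applies. The new step is a parity argument in the style of Doignon, Bell and Scarf. It lets a very large branching tree share only $O(n2^n)$ choices of direction.

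### Standard tools

We use polynomial-time linear programming and Smith normal form [19], and the following facts.

- **Integer programming** in $r$ variables is solvable in time $r^{O(r)}L^{O(1)}$ [8].
- **Flatness** [3]. There is a nondecreasing integer function $\omega_0(r)=r^{O(1)}$ such that a convex body in $\mathbb R^r$ without integer points has width at most $\omega_0(r)$ along some nonzero integer vector. The width along $\ell$ is $\max\ell x-\min\ell x$.
- **Minkowski–Radon.** A convex body $R\subset\mathbb R^r$ with centroid $c$ satisfies $c-R\subseteq r(R-c)$.
- **Blichfeldt** [3]. A convex body of volume $V$ contains at least $V$ points whose pairwise differences are integer vectors.
- **Pikhurko** [15]. Let $G$ be a lattice polytope of dimension at most $n$ with a lattice point in its relative interior. Then it has such a point $u$ with $u-G\subseteq\alpha(G-u)$, where $\alpha=8n\cdot15^{2^{2n+1}}$.

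## 2. Hardness: proof of Theorem 2

Let the sets be $S_1,\dots,S_N$, with $N\ge1$ and a nonempty universe. We may assume $k=2^a$, by adding new elements with their own singleton sets and raising the budget accordingly.

Assign the first few primes $p_e$ to the elements $e$, and put
$$M=\prod_e p_e,\qquad b_j=\prod_{e\notin S_j}p_e .$$
The sets $S_{j_1},\dots,S_{j_k}$ form a cover exactly when no $p_e$ divides all of the $b_{j_i}$. Equivalently,
$$1\in b_{j_1}\mathbb Z+\dots+b_{j_k}\mathbb Z+M\mathbb Z. \tag{1}$$

### 2.1 Storing the instance in one fraction

Given integers $0<A<R$, call an integer $u\ge1$ a *record* if
$$(Au\bmod R)<(Au'\bmod R)\quad\text{for all }1\le u'<u.$$

**Lemma 5.** One can compute in polynomial time integers $A,R$ and $X>1$, with $X\equiv1\pmod M$, such that the residues modulo $M$ of the records in $[1,X]$ are exactly those of $\bigcup_j(1+b_j\mathbb Z)$.

*Proof.* Given integers $c_1,\dots,c_s\ge2$, define
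$$q_0=0,\quad q_1=1,\quad q_{i+1}=c_iq_i-q_{i-1},$$
$$r_{s+1}=0,\quad r_s=1,\quad r_{i-1}=c_ir_i-r_{i+1}.$$
The $q_i$ strictly increase and the $r_i$ strictly decrease. Put $R=r_0$ and $A=r_1$. We first show that the records are exactly $q_1,\dots,q_{s+1}$.

The vectors $e_i=(q_i,r_i)$ satisfy $e_{i+1}=c_ie_i-e_{i-1}$. Hence every consecutive pair is a basis of the lattice
$$\mathbb Ze_0+\mathbb Ze_1=\{(u,\rho)\in\mathbb Z^2:\rho\equiv Au\pmod R\}.$$
The cones spanned by consecutive pairs cover the nonnegative quadrant. So for each $u\ge1$, the point $(u,\,Au\bmod R)$ dominates some $e_j$ with $j\ge1$ coordinatewise. Also, $r_j=Aq_j\bmod R$ for $j\ge1$.

If $u$ is none of the $q_i$, the dominated point has $q_j<u$, so $u$ is not a record. If $1\le u'<q_i$, then $(u',\,Au'\bmod R)$ dominates some $e_j$ with $j<i$, so $Au'\bmod R\ge r_j>r_i$. Thus $q_i$ is a record.

Now take $s=NM+1$ and choose the $c_i$ in $N$ phases. Phase $j$ starts at $i=(j-1)M+1$, where inductively $q_i\equiv1\pmod M$. Since
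$$q_{i+1}-q_i=(q_i-q_{i-1})+(c_i-2)q_i,$$
we can choose $c_i\in[2,M+1]$ so that $q_{i+1}-q_i\equiv b_j\pmod M$. Set the next $M-1$ coefficients equal to 2. Then $q_{i+h}\equiv1+hb_j$ for $0\le h\le M$.

Finally put $X=Mq_s+1$ and $c_s=X+1$. Then $q_s\le X<q_{s+1}$, so the records in $[1,X]$ have the required residues.

Although $s$ is exponentially large, a run of $h$ coefficients equal to 2 acts by the matrix $\begin{pmatrix}h+1&-h\\ h&1-h\end{pmatrix}$. So $A,R,X$ are obtained by multiplying $O(N)$ matrices of polynomial bit length. ∎

### 2.2 Packing

Call a digit $\delta\in[0,X-1]$ *good* if $\delta+1$ is a record, and *bad* otherwise. A digit $\delta$ is bad exactly when there are integers $u',v,v'\in[0,X]$ with
$$1\le u'\le\delta,\qquad 0\le Au'-Rv'\le A(\delta+1)-Rv\le R-1. \tag{2}$$

An integer $z\in[0,X^k)$ is congruent modulo $M$ to the sum of its $k$ digits in base $X$. By Lemma 5 and (1), a cover exists if and only if some such $z\equiv1\pmod M$ has only good digits.

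Put $Y=(X^k-1)/M$. Then there is no cover if and only if
$$\text{for every } y\in\{0,\dots,Y-1\},\text{ some digit of } z=1+My \text{ is bad.} \tag{3}$$
It remains to express "$\delta$ is one of the $k$ digits of $z$". We do this in two ways.

**Few variables.** Use integers $\delta\in[0,X-1]$, $h\in[0,X^k]$ and $\varepsilon\in\{0,1\}^a$. Let $d_i(\varepsilon)$ be the Hamming distance from $\varepsilon$ to the binary expansion of $i$. This is an affine function of $\varepsilon$. For each $0\le i<k$, impose
$$-X^{2k+1}d_i(\varepsilon)\le z-X^i\delta-X^{i+1}h\le X^i-1+X^{2k+1}d_i(\varepsilon).$$
When $d_i(\varepsilon)\ge1$, this constraint holds automatically. For the remaining index $i$, it can be satisfied exactly when $\delta$ is the $i$th digit of $z$.

Together with (2), this expresses (3) using $a+5$ existential variables. Part (a) follows.

**Few variables and few inequalities.** Put $z_a=z$. For $j=a,\dots,1$, introduce integers $h_j,l_j,z_{j-1}\in[0,X^{2^{j-1}}-1]$ and $\varepsilon_j\in\{0,1\}$ with
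$$z_j=X^{2^{j-1}}h_j+l_j,\qquad |z_{j-1}-l_j|\le X^k\varepsilon_j,\qquad |z_{j-1}-h_j|\le X^k(1-\varepsilon_j).$$
Thus $z_{j-1}$ is the lower or upper half of $z_j$, and $\delta=z_0$ ranges over the digits of $z$.

Add (2) and $0\le y\le Y-1$. We obtain a bounded system $\Sigma$ with $O(\log k)$ nonnegative variables and $O(\log k)$ inequalities. Statement (3) says that $\Sigma$ has an integer solution for each $y\in\{0,\dots,Y-1\}$.

### 2.3 From systems to coins

The next lemma is the classical aggregation of equations, which is packing applied to the constraints.

**Lemma 6.** Suppose $m$ integer inequalities define a polytope in $\mathbb R_{\ge0}^{\nu}$, and let $d=\nu+m+1$. One can compute in polynomial time positive integers $w_1,\dots,w_d,\beta$ such that projection to the first $\nu$ coordinates is a bijection from $\{\xi\in\mathbb N^d:w\cdot\xi=\beta\}$ to the integer points of the polytope.

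*Proof.* Add slack variables to obtain equations $E\xi=f$. Compute an integer bound $U\ge1$ on the coordinate sum of their nonnegative solutions. Add one more slack variable, so that $\sum_i\xi_i=U$.

Choose an integer $b$ exceeding every $|(E\xi-f)_j|$ on the simplex $\{\xi\ge0:\sum_i\xi_i=U\}$. At integer points of this simplex, $E\xi=f$ is equivalent to the vanishing of
$$\gamma\cdot\xi-\varphi:=\sum_j b^{j-1}(E\xi-f)_j .$$

Put $C=1+(U+1)\|\gamma\|_\infty+|\varphi|$ and take the equation
$$C\Big(\sum_i\xi_i-U\Big)+\gamma\cdot\xi-\varphi=0 .$$
If $\xi\in\mathbb N^d$ and $\sum\xi_i\ne U$, then $\sum\xi_i\le(U+1)|\sum\xi_i-U|$. Hence $|\gamma\cdot\xi-\varphi|<C|\sum\xi_i-U|$, and $\xi$ is not a solution. So $w_i=C+\gamma_i$ and $\beta=CU+\varphi$ work. ∎

Apply Lemma 6 to $\Sigma$, with $y$ as its first variable. Multiply $w$ and $\beta$ by $Y$, so that $\gcd(\beta+1,Y)=1$. The group
$$\Gamma=\mathbb Z/(\beta+1)\times\mathbb Z/Y$$
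is then cyclic of order $D=(\beta+1)Y$. With $K=\beta+Y$, give it the following generators and costs.

| generator | cost |
|---|---|
| $(w_1,1)$ | $Kw_1$ |
| $(w_i,0)$ for $2\le i\le d$ | $Kw_i$ |
| $(1,0)$ | $K+1$ |
| $(0,1)$ | $1$ |

Let $\operatorname{dist}(g)$ be the least cost of writing $g$ as a sum of generators. We claim that
$$(3)\text{ holds}\iff\max_{g\in\Gamma}\operatorname{dist}(g)\le K\beta. \tag{4}$$

If $g=(b,y)$ with $0\le b<\beta$, the last two generators give cost at most $(K+1)(\beta-1)+Y-1<K\beta$.

Now let $g=(\beta,y)$, and take a representation with multiplicities $\xi\in\mathbb N^d$ for the first $d$ generators and $\eta,\eta'$ for the last two. Then $w\cdot\xi+\eta\equiv\beta\pmod{\beta+1}$, so $w\cdot\xi+\eta\ge\beta$. The cost is
$$K(w\cdot\xi+\eta)+\eta+\eta'\ge K\beta.$$
Equality is attainable exactly when some $\xi$ has $w\cdot\xi=\beta$ and $\xi_1\equiv y\pmod Y$. Every solution of $w\cdot\xi=\beta$ has $0\le\xi_1<Y$, so (4) follows.

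Identify $\Gamma$ with $\mathbb Z/D$ by the Chinese remainder theorem. Take the coin $D$. For each generator, with residue $\rho\in[0,D)$ and cost $c$, take the coin $D^2c+\rho$. These $d+3=O(\log k)$ coins have gcd 1.

A cheapest representation of $g$ has fewer than $D$ summands, since otherwise a nonempty subsum vanishes and can be deleted. So the least payable amount in residue class $g$ lies in
$$\big[D^2\operatorname{dist}(g),\ D^2(\operatorname{dist}(g)+1)\big).$$
The Frobenius number is the largest of these least amounts, minus $D$. By (4), it is at least $\theta=D^2(K\beta+1)-D$ exactly when (3) fails. This proves part (b). ∎

Since $D\ge Y\ge X^{k-1}$, the output has length $L\ge k$. So it has $O(\log L)$ coins, as stated in Corollary 3.

## 3. The algorithm: proof of Theorem 1

Call a set *lattice-free* if it contains no integer point. Put $\omega=2n^2\omega_0(n)$.

Let $\mathcal O$ be the ring of rationals with odd denominator. Points of $\mathcal O^n$ fall into $2^n$ *parity classes* modulo $2\mathcal O^n$. The midpoint of two points in the same class lies in $\mathcal O^n$. Note also that $\mathcal O\cap\frac12\mathbb Z=\mathbb Z$.

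### 3.1 Candidate directions

The first lemma is a variant of the width-direction lemmas of [6, 9].

**Lemma 7.** Let $A$ be an integer $m\times n$ matrix, $U$ a positive integer, and $W\subseteq\mathbb R^n$ a subspace given by at most $n$ integer equations. Suppose all these integers have at most $s$ bits. In time $(C_nms)^{O(n)}$ one can compute a basis of $W^\perp\cap\mathbb Z^n$ and a list $\mathcal L(W)\subset\mathbb Z^n$, all with entries of $2^{O(n^2)}s$ bits, with the following property.

Let $K=\{x:Ax\le b\}\subseteq[-U,U]^n$ be lattice-free. Let $F$ be a translate of $W$ that meets $K$ and contains an integer point. Then some $\ell\in\mathcal L(W)$ is nonconstant on $F$, and $K\cap F$ has width at most $\omega$ along $\ell$.

*Proof.* Let $r=\dim W$. Compute a unimodular matrix $V=(V_1\mid V_2)$ whose first $r$ columns form a basis of $W\cap\mathbb Z^n$. This takes $O(n^2)$ extended-gcd column operations, each of which multiplies bit lengths by at most a constant.

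The last $n-r$ rows of $V^{-1}$ form a basis of $W^\perp\cap\mathbb Z^n$. Each $\lambda\in\mathbb Z^r$ extends to the integer row $\ell=(\lambda,0)V^{-1}$, which satisfies $\ell V_1=\lambda$.

Use the coordinates $V_1$ on $F$, with an integer point as origin. Then $K\cap F$ becomes a nonempty lattice-free polytope $R=\{v\in\mathbb R^r:Cv\le e\}$, where $C=AV_1$. In particular $r\ge1$. We list the extensions of the following vectors:

- all nonzero rows of $C$;
- for each set $I$ of $r$ independent rows, and each choice of powers of two $1\le\tau_i\le2U\|A_i\|_1$ for $i\in I$, a nonzero integer vector $\lambda$ minimizing the width of $\Pi=\{v:|C_iv|\le\tau_i\text{ for }i\in I\}$.

If $\lambda=\sum_{i\in I}\mu_iC_i$, the width of $\Pi$ along $\lambda$ is $2\sum|\mu_i|\tau_i$. So a minimizer can be found by integer programming in $O(n)$ variables. Comparison with a row $C_i$ gives $\sum|\mu_i|\le\max\tau_i$, which bounds its bit length.

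We now verify the property. If $R$ is not full-dimensional, some nonzero row of $C$ is constant on it, and we are done.

Otherwise keep only the rows defining facets. Let $c$ be the centroid of $R$ and put $\sigma_i=e_i-C_ic$. By Minkowski–Radon,
$$-r\sigma_i\le C_i(v-c)\le\sigma_i\qquad(v\in R).$$
If some $\sigma_i<1$, then $R$ has width at most $r+1\le\omega$ along $C_i$.

In the remaining case, $1\le\sigma_i\le2U\|A_i\|_1$ for all $i$. Choose powers of two with $\tau_i\le\sigma_i<2\tau_i$, and choose $I$ to maximize $|\det(C_i/\tau_i)_{i\in I}|$. By Cramer's rule, each $C_j/\tau_j$ is a combination of the chosen rows $C_i/\tau_i$ with coefficients in $[-1,1]$. Hence
$$\tfrac1r\Pi\subseteq R-c\subseteq2r\Pi .$$
By flatness, $\Pi$ has width at most $r\omega_0(r)$ along its listed vector. So $R$ has width at most $2r^2\omega_0(r)\le\omega$ along that vector. ∎

### 3.2 Refuting a lattice-free polytope in few rounds

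Fix a nonempty lattice-free polytope $K=\{x:Ax\le b\}\subseteq[-U,U]^n$. We describe a process that constructs integer $n\times n$ matrices $E_1,E_2,\dots$, one per round. The process is used only in the analysis of the algorithm.

For a set $J$ of round numbers, let $E_J$ be the matrix obtained by stacking the $E_t$ with $t\in J$, and let $W_J=\ker E_J$. A *label* is a pair $(J,u)$ with $u=(u_t)_{t\in J}$ and each $u_t\in\mathbb Z^n$. Its *flat* is
$$F(J,u)=\{x\in\mathbb R^n:E_Jx=u\}.$$
A label is *live* if its flat meets both $K$ and $\mathcal O^n$, not necessarily at the same point.

Given labels $(J_i,u^i)$ and positive weights $\lambda_i$ summing to 1, their *combination* is the pair
$$J=\bigcap_iJ_i,\qquad u=\sum_i\lambda_i\,u^i|_J .$$
If all the given flats meet $K$, then so does $F(J,u)$, by convexity.

The process maintains a finite family $\mathcal F$ of live labels with the following invariant.

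> (∗) If a combination of members of $\mathcal F$ is a live label, then it belongs to $\mathcal F$.

Initially $\mathcal F$ contains only the empty label, whose flat is $\mathbb R^n$. While $\mathcal F$ is nonempty, round $t$ proceeds as follows.

**Step 1: choose a face.** Choose $J$ inclusion-minimal among the index sets of members. Let $\Lambda$ be the lattice of integer vectors in $E_J(\mathcal O^n)$, and put
$$S=\{u'|_J:(J',u')\in\mathcal F,\ J'\supseteq J\}\subseteq\Lambda .$$
Consider the faces of $\operatorname{conv}S$, including $\operatorname{conv}S$ itself, whose relative interior contains some $u^0$ with $(J,u^0)\in\mathcal F$. Let $G$ be a maximal one, and put
$$\mathcal D_t=\{(J',u')\in\mathcal F:J'\supseteq J,\ u'|_J\in G\}.$$

**Step 2: choose a central flat.** Every $u\in\Lambda\cap\operatorname{relint}G$ is a convex combination, with positive weights, of $u^0$ and the vertices of $G$. So (∗) gives
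$$(J,u)\in\mathcal F\quad\text{for all }u\in\Lambda\cap\operatorname{relint}G. \tag{5}$$
By Pikhurko's theorem, one such point $u^*$ satisfies $u^*-G\subseteq\alpha(G-u^*)$. Put $F^*=F(J,u^*)$.

**Step 3: choose the matrix.** Start $E_t$ with the basis of $W_J^\perp\cap\mathbb Z^n$ from Lemma 7. If $F^*$ contains an integer point, add the row $\ell\in\mathcal L(W_J)$ that Lemma 7 provides for $F^*$, and call the round *proper*. Pad with zero rows.

**Step 4: split.** Replace each $(J',u')\in\mathcal D_t$ by all live labels $(J'\cup\{t\},(u',u_t))$ with $u_t\in\mathbb Z^n$. Call these its *children*. There are finitely many, because $K$ is bounded.

Define
$$T=(n+1)2^{n+1},\qquad w=(1+\alpha)\omega,\qquad H=(n+1)\big(w+n!\,(\alpha+2)^n(w+1)^T\big).$$
Note that $H=2^{2^{O(n)}}$.

**Lemma 8.** The process preserves (∗), and $\mathcal F$ is empty after at most $T$ rounds.

*Proof.* **The invariant.** Suppose a member of $\mathcal F$ is a combination of members. Since $G$ is a face of $\operatorname{conv}S$, it belongs to $\mathcal D_t$ if and only if all the members being combined do.

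Let a live label $Z$ be a combination of members of the new family. Combine their parents with the same weights, treating an unsplit member as its own parent. The result $Z'$ is $Z$ with coordinate $t$ deleted, if present. So $Z'$ is live and belongs to the old family.

If all the parents are in $\mathcal D_t$, then $Z'\in\mathcal D_t$ and $Z$ is one of its children. Otherwise $Z=Z'\notin\mathcal D_t$. In both cases $Z$ belongs to the new family.

**Termination.** Choose $x^*\in F^*\cap\mathcal O^n$, and charge round $t$ to the parity class $c$ of $x^*$. We claim that every member $(J',u')$ whose flat contains a point $x'$ of class $c$ belongs to $\mathcal D_t$.

Combine $(J,u^*)$ and $(J',u')$ with equal weights. The result is $(J\cap J',u'')$, where
$$u''=E_{J\cap J'}\,\frac{x^*+x'}2 .$$
The entries of $u''$ lie in $\mathcal O\cap\frac12\mathbb Z=\mathbb Z$. So this pair is a live label, and by (∗) it is a member.

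Minimality of $J$ now gives $J'\supseteq J$. The face of $\operatorname{conv}S$ with $u''$ in its relative interior contains both $u^*$ and $u'|_J$. Since it contains $u^*$, it contains $G$, and by maximality it equals $G$. This proves the claim.

Flats only shrink when split. So after round $t$, every member whose flat contains a point of class $c$ has an index set containing $J\cup\{t\}$.

Suppose the next round charged to $c$ chooses the index set $\tilde J$. Then $W_{\tilde J}\subseteq W_J$, and the inclusion is strict if round $t$ was proper.

If $W_{\tilde J}=W_J$, the new central flat is a translate of $W_J$ on which a basis of $W_J^\perp\cap\mathbb Z^n$ takes integer values. This basis extends to a unimodular matrix, so the flat contains an integer point. The new round is therefore proper.

Thus each dimension $0,\dots,n$ of $W_J$ occurs in at most two rounds charged to $c$. Summing over the $2^n$ classes gives at most $T$ rounds. ∎

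A round may split doubly exponentially many flats. The next lemma describes all these splits with only $n+1$ integer vectors.

**Lemma 9.** For each round $t$ there are $g_{t,0},\dots,g_{t,n}\in\mathbb Z^n$ with the following property. For each member of $\mathcal D_t$, with flat $F$, there are integers $m_i$ with $|m_i|\le H$ such that
$$\Big\|E_tx-\sum_{i=0}^n m_ig_{t,i}\Big\|_\infty\le H\qquad\text{for all }x\in K\cap F. \tag{6}$$

*Proof.* Use the notation of round $t$. For $v\in G$, put $K_v=\{x\in K:E_Jx=v\}$. These sets are nonempty at the vertices of $G$, and hence throughout $G$.

Given $v\in G$, the point $v'=u^*+(u^*-v)/\alpha$ lies in $G$. For any $z\in K_{v'}$,
$$\frac{K_v+\alpha z}{1+\alpha}\subseteq K\cap F^* .$$
The set $K\cap F^*$ has width at most $\omega$ along each row of $E_t$. Therefore
$$\|E_t(x-x')\|_\infty\le w\qquad(v\in G,\ x,x'\in K_v). \tag{7}$$
At most one row of $E_t$ is nonconstant on $K_v$. So each member has at most $w+1$ children, and $|\mathcal F|\le(w+1)^T$ throughout.

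Next we bound the volume of $G$, measured relative to $\Lambda\cap\operatorname{aff}G$. The difference body of $(G-u^*)/(\alpha+2)$ lies in the relative interior of $G-u^*$. Blichfeldt's theorem and (5) give
$$\operatorname{vol}G\le(\alpha+2)^n|\mathcal F| .$$

Choose vertices $v_0,\dots,v_r$ of $G$ spanning a simplex of maximum volume, where $r=\dim G\le n$. Its normalized volume $\Delta$ is a positive integer, at most $n!(\alpha+2)^n(w+1)^T$. By Cramer's rule and maximality, each $v\in G\cap\Lambda$ has barycentric coordinates $\mu_i=m_i/\Delta$, with integers $|m_i|\le\Delta$.

Fix points $x_i\in K_{v_i}$. Let $v\in G\cap\Lambda$ and $x\in K_v$, and put $\vartheta=\sum_{\mu_i>0}\mu_i\le n+1$. The two points
$$\frac1\vartheta\Big(x+\sum_{\mu_i<0}|\mu_i|x_i\Big)\qquad\text{and}\qquad\frac1\vartheta\sum_{\mu_i>0}\mu_ix_i$$
lie in $K$, and $E_J$ maps them to the same point of $G$. By (7),
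$$\Big\|E_tx-\sum_i\mu_iE_tx_i\Big\|_\infty\le(n+1)w .$$

Put $g_{t,i}=\lfloor E_tx_i/\Delta\rfloor$ for $i\le r$, and $g_{t,i}=0$ for $i>r$. Rounding adds at most $(n+1)\Delta$ to the error. For each member of $\mathcal D_t$, the set $K\cap F$ lies in some $K_v$ with $v\in G\cap\Lambda$, so (6) follows. ∎

### 3.3 Sampling the parameters

Given rational affine functions on $\mathbb R^\nu$, say that $z,z'\in\mathbb Z^\nu$ have the *same type* if, for each given function $f$,
$$\operatorname{sign}f(z)=\operatorname{sign}f(z')\qquad\text{and}\qquad f(z)\in\mathcal O\iff f(z')\in\mathcal O .$$

**Lemma 10.** If the functions have total bit length $s\ge\nu+1$, then in time $s^{O(\nu)}$ one can compute a set of integer points representing every type.

*Proof.* Fix $z\in\mathbb Z^\nu$. For each $f$, let $e_f\ge0$ be least with $2^{e_f}f(z)\in\mathcal O$, and put $\tilde f=2^{e_f}f$. Note that $e_f\le s$.

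Among the $\tilde f$, choose a basis of their rational span whose determinant, relative to any fixed basis, has least 2-adic valuation. It has at most $\nu+1$ elements. By Cramer's rule, every $\tilde f$ is an $\mathcal O$-linear combination of them.

Suppose $z'\in\mathbb Z^\nu$ satisfies $\tilde f(z')-\tilde f(z)\in2\mathcal O$ for the basis functions. Then it does so for every $\tilde f$. If $e_f=0$, this gives $f(z')\in\mathcal O$. If $e_f>0$, then $\tilde f(z)$ is a unit of $\mathcal O$. Hence so is $\tilde f(z')$, and $f(z')\notin\mathcal O$.

Accordingly, enumerate all choices of at most $\nu+1$ functions $f$, each with an exponent $e\le s$ and a parity $\epsilon\in\{0,1\}$. Each condition $2^ef(z')\in\epsilon+2\mathcal O$ is a linear congruence modulo a power of two, so it costs one extra integer variable.

Also enumerate the $s^{O(\nu)}$ sign vectors realized over $\mathbb R^\nu$, by inserting the hyperplanes one at a time and using linear programming. For each combined choice, solve the resulting integer program in at most $2\nu+1$ variables. Keep a solution whenever one exists. ∎

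### 3.4 Proof of Theorem 1

Write the fibres of $P$ as $K_y=\{x:Ax\le b-By\}$, with integer data. Compute an integer $U$ of $L^{O(1)}$ bits with $P\subseteq[-U,U]^{p+n}$.

**The algorithm.** Enumerate all sequences $E_1,\dots,E_{T'}$ with $0\le T'\le T$ in which each $E_t$ has the form of Step 3. That is, choose $J\subseteq\{1,\dots,t-1\}$, take the computed basis of $W_J^\perp\cap\mathbb Z^n$, and optionally add one row from $\mathcal L(W_J)$.

For each sequence, introduce vector variables $g_{t,i}\in\mathbb Z^n$ for $1\le t\le T'$ and $0\le i\le n$. An *expression for round $t$* is a formal sum
$$\sum_i m_ig_{t,i}+e,\qquad m_i\in\mathbb Z,\ e\in\mathbb Z^n,\quad |m_i|\le H,\ \|e\|_\infty\le H.$$
A *symbolic label* is a set $J$ of rounds together with one expression for each $t\in J$. There are at most $C_n$ symbolic labels, and each has a flat depending on $g$.

We list affine functions of $(y,g)$ so that the type of $(y,g)$ determines the following three things.

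1. *Whether $y\in Q$.* List the functions defining $Q$.

2. *The real feasibility of every system in $x$ drawn from the following pool.* The pool consists of the inequalities of $K_y$, and all weak or strict comparisons between a coordinate of $E_tx$ and the same coordinate of an expression for round $t$.

   The coefficients of $x$ in the pool are fixed. By Motzkin's transposition theorem [19], feasibility depends only on the signs obtained by applying the minimal nonnegative dependencies among these rows to the right-hand sides. Each such dependency involves at most $n+1$ rows. So $(C_nL)^{O(n)}$ affine functions suffice.

3. *Whether the flat of each symbolic label meets $\mathcal O^n$.* By the Smith normal form of $E_J$, solvability of $E_Jx=u$ over $\mathcal O$ says that certain rational linear functions of $u$ vanish and certain others lie in $\mathcal O$. List these functions.

Apply Lemma 10 to the list. For each sample $(y',g')$ with $y'\in Q$, test by integer programming whether $K_{y'}$ is lattice-free. Answer "false" if this ever happens, and "true" otherwise.

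**Correctness.** The answer "false" is always justified. Conversely, suppose $K_y$ is lattice-free for some $y\in Q\cap\mathbb Z^p$. If $K_y$ is empty, then items 1 and 2 show that the empty sequence produces a sample $y'\in Q$ with $K_{y'}$ empty.

Otherwise run the process of §3.2 on $K_y$. By Lemma 8, its sequence of matrices is among those enumerated. Let $g$ be given by Lemma 9.

For each member split in round $t$, fix an expression $\gamma=\sum_i m_ig_{t,i}$ satisfying (6). Each of its children has new coordinate $\gamma(g)+e$ for a unique $e$, and $\|e\|_\infty\le H$. In this way every member arising in the process receives a symbolic label.

Let $(y',g')$ be a sample of the same type as $(y,g)$. Then $y'\in Q$. Suppose for contradiction that $x\in K_{y'}\cap\mathbb Z^n$. We show that at every stage, some member of $\mathcal F$ has a symbolic label whose flat at $g'$ contains $x$.

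This holds initially, and it persists in any round that does not split that member. Suppose round $t$ splits it. Statement (6) asserts the infeasibility of $2n$ systems from item 2, so it also holds at $(y',g')$. Hence
$$E_tx=\gamma(g')+e\quad\text{for some }e\in\mathbb Z^n\text{ with }\|e\|_\infty\le H.$$
Extend the symbolic label by the expression $\gamma+e$. At $g'$ its flat contains $x$, so it meets both $K_{y'}$ and $\mathcal O^n$. By items 2 and 3, the extended label is live at $(y,g)$. It is therefore one of the children, which completes the induction.

But $\mathcal F$ ends empty, a contradiction. So $K_{y'}$ is lattice-free, and the algorithm answers "false".

**Running time.** By Lemma 7, all matrix entries have at most $2^{O(n^2T)}L^{O(1)}\le C_nL^{O(1)}$ bits. So the sequences can be enumerated in time $(C_nL)^{O(nT)}$.

For each sequence, Lemma 10 is applied with
$$s=(C_nL)^{O(n)},\qquad \nu\le p+n(n+1)T=p+O(n^32^n).$$
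The total time is $(C_nL)^{O(np+n^42^n)}$.

**The Frobenius number.** We have $\mathrm{Fr}(a)<(\max_i a_i)^2$. So for $\theta\ge0$, the inequality $\mathrm{Fr}(a)<\theta$ says that each integer $y\in[\theta,(\max_i a_i)^2]$ equals $a\cdot x$ for some $x\in\mathbb N^d$. This is a PIP instance with $p=1$ and $n=d$. Binary search on $\theta$ finishes the proof. ∎

## 4. Counting: proof of Theorem 4

A counting problem has no quantifier alternation with which to recognize records. Instead we store a list in the lattice-point counts of one parallelogram. Related encodings by counts in translated polygons and polytopes appear in [5, 14].

**Lemma 11.** Let $g_1,\dots,g_N$ be even integers in $[2B,4B)$, where $B\ge1$ is an integer. One can compute in polynomial time a half-open lattice parallelogram $\Pi\subset\mathbb R^2$, an integer linear form $\varphi$, and integers $M,\kappa$ such that for every even $r\in[2B,4B)$,
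$$\#\{x\in\Pi\cap\mathbb Z^2:\varphi(x)\equiv r\pmod M\}=\kappa+\#\{j:g_j=r\}.$$

*Proof.* Put $M=4\prod_jg_j-1$ and $h_j=(M+1)/g_j$. Each $g_j$ is a unit modulo $M$, with inverse $h_j$.

Let $v_0=(1,0)$, $v_1=(0,1)$ and $\varphi(x)=x_1+g_1x_2$. Define $v_{i+1}=c_iv_i-v_{i-1}$, choosing $c_i\in[2,M+1]$ so that
$$\varphi(v_0),\dots,\varphi(v_{2N})\equiv1,g_1,1,g_2,\dots,1,g_N,1\pmod M.$$
This is possible because each listed residue is a unit.

We have $\det(v_i,v_{i+1})=1$, and the second coordinates of the $v_i$ increase. Hence the cone $\{\lambda v_0+\mu v_{2N}:\lambda>0,\ \mu\ge0\}$ is the disjoint union of the analogous half-open cones on the pairs $v_i,v_{i+1}$. Put
$$\Pi=\{\lambda v_0+\mu v_{2N}:0<\lambda\le1,\ 0\le\mu<1\}.$$
Comparing generating functions gives the identity of rational functions
$$\frac{\sum_{x\in\Pi\cap\mathbb Z^2}z^x}{(1-z^{v_0})(1-z^{v_{2N}})}=\sum_{i=0}^{2N-1}\frac{z^{v_i}}{(1-z^{v_i})(1-z^{v_{i+1}})}.$$

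Substitute $z^x=\zeta^{\varphi(x)}$, where $\zeta^M=1$ and $\zeta\ne1$. No denominator vanishes. Using $\zeta=\zeta^{g_jh_j}$, we get
$$\sum_{x\in\Pi\cap\mathbb Z^2}\zeta^{\varphi(x)}=\sum_j(\zeta+\zeta^{g_j})\frac{1-\zeta}{1-\zeta^{g_j}}=\sum_j\Big(\sum_{i=0}^{h_j-1}\zeta^{ig_j+1}+\sum_{i=1}^{h_j}\zeta^{ig_j}\Big).$$

Two functions on $\mathbb Z/M$ with the same nontrivial Fourier coefficients differ by a constant. So each residue occurs as an exponent on the left exactly $\kappa$ more times than on the right, where
$$\kappa=\frac{\det(v_0,v_{2N})-2\sum_jh_j}{M}.$$

The exponents on the right lie in $[1,M+1]$, and $2\le r<M$. So an exponent is congruent to $r$ only if it equals $r$. The exponents $ig_j+1$ are odd. Finally, $ig_j=r$ forces $i=1$, because $r<2g_j$. ∎

A $k$-SUM instance consists of integers $t_1,\dots,t_N\in[0,B)$ and a target $\tau$. Its solutions are the index tuples $(j_1,\dots,j_k)$ with $\sum_it_{j_i}=\tau$.

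Apply Lemma 11 with $g_j=2(B+t_j)$, and let $f(t)$ be the count at $r=2(B+t)$. Then $f(t)-\kappa$ is the multiplicity of $t$ in the list. Let $\mathcal S$ be the set of integer tuples $(s_1,\dots,s_k)\in[0,B)^k$ with sum $\tau$. By symmetry, the number of solutions is
$$\sum_{s\in\mathcal S}\prod_{i=1}^k(f(s_i)-\kappa)=\sum_{j=0}^k\binom kj(-\kappa)^{k-j}Z_j,\qquad Z_j=\sum_{s\in\mathcal S}\prod_{i=1}^jf(s_i).$$

The number $Z_j$ counts the integer solutions of
$$s\in\mathcal S,\qquad x^{(i)}\in\Pi,\qquad\varphi(x^{(i)})=2(B+s_i)+Mq_i\quad(1\le i\le j).$$
This is a bounded system with $O(k)$ variables and inequalities. Replace its strict integer inequalities by weak ones, and translate it into the nonnegative orthant. Lemma 6 then turns $Z_j$ into a denumerant with $O(k)$ coins.

It remains to recall the standard reduction from counting $h$-cliques, which is #W[1]-hard [7]. Let the vertex set be $\{1,\dots,\nu\}$. Use $k=h+\binom h2$ classes of vectors. There is one coordinate for each class, and one for each ordered pair $(i,j)$ of distinct elements of $\{1,\dots,h\}$.

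- Class $i$ has a vector for each vertex $a$, with entry $a$ at all coordinates $(i,j)$.
- Class $\{i<j\}$ has a vector for each edge $a<b$, with entry $\nu-a$ at $(i,j)$ and entry $\nu-b$ at $(j,i)$.

Each vector also has entry 1 at its class coordinate, and all other entries are 0. The target has 1 at each class coordinate and $\nu$ at each pair coordinate. Read the vectors as integers in base $k\nu+1$, so that no carries occur. The resulting $k$-SUM instance has exactly $k!$ solutions for each $h$-clique. ∎
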